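\documentclass[10pt]{llncs}

\usepackage{amsmath,amssymb}

\newcommand{\out}{\mathit{output}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Set Intersection and Two-Patterns Matching\\ in Linear Space Below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
We show that any collection of sets of total size $N$ can be stored in $O(N)$ words
so that the intersection of two of them is reported in worst case time
$O(N^{1/2-\eps}(\out+1)^{1/2+\eps})$, where $\eps>0$ is an absolute constant.
This improves the square root bound of Cohen and Porat by a polynomial factor.
The same bounds hold for \emph{two-dimensional substring indexing}
and for \emph{document listing} with two patterns.
It also follows that the Strong SetDisjointness Conjecture fails
for every query time $N^{\tau}$ with $0<\tau<1/2$.
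\end{abstract}

\section{Introduction and Related Work}
A conjunctive query to a search engine or a database asks for the elements common to two stored sets.
The sets are known in advance, and they are often much larger than the answer.
The \emph{fast set intersection} problem asks how quickly such a query can be answered
after preprocessing a collection of sets of total size $N$.
Since the collections are large, the case of linear space is of special interest.

Cohen and Porat \cite{CP10} introduced the problem and solved it in $O(N)$ space
with $O(\sqrt{N(\out+1)})$ query time, where $\out$ is the size of the answer.
They applied their solution to two-dimensional substring indexing \cite{FKMS01}
and to document listing for two patterns \cite{Muthu02}.
Hon et al. \cite{HSTV10} reduced the space for two patterns to linear.
Kopelowitz et al. \cite{KPP15} used word-level parallelism to gain logarithmic factors for set intersection,
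and Kopelowitz and Vassilevska Williams \cite{KV20} studied the preprocessing time.
Afshani and Nielsen \cite{AN16} proved strong lower bounds for these problems on the pointer machine.
Goldstein et al. \cite{GKLP17} conjectured that deciding in time $T$ whether two of the sets intersect
requires $\tilde\Omega(N^2/T^2)$ space.
This is the \emph{Strong SetDisjointness Conjecture},
and it would make the exponent $1/2$ optimal for linear space.

There has been recent progress when much more than linear space is allowed.
Alman and Vassilevska Williams \cite{AV26} preprocess $m$ sets over a universe of size $D\le m^{1/18}$
in $O(m^2/D^{0.063})$ time, and then return the size of an intersection in $O(D^{0.437})$ time.
Their data structure returns entries of a thin matrix product, and wider products are treated in \cite{Wide26}.
Tomar, as reported in \cite[Sect.~1.2]{Smith26},
refuted the Strong SetDisjointness Conjecture for a range of small polynomial query times.
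Smith \cite{Smith26} reports an intersection in $O(N^\tau+\out)$ time
using $O(N^{2-\tau-\eta})$ space, where $0<\tau<1$ and $\eta=\min\{\tau/14,(1-\tau)/85\}$.
This refutes the companion conjecture of \cite{GKLP17} for reporting,
but the space is superlinear for every $\tau$.
To our knowledge, no polynomial improvement over \cite{CP10} was known in linear space,
even for deciding whether the intersection is empty.

We give such an improvement, with no assumption on the sets or on the universe.
For an absolute constant $\eps>0$, our solution uses $O(N)$ space and has worst case query time
\[
O\bigl(N^{1/2-\eps}(\out+1)^{1/2+\eps}\bigr).
\]
This is smaller than the bound of \cite{CP10} by a factor of $(N/(\out+1))^{\eps}$.
For every $T\ge1$ we can also decide emptiness in $O(T)$ time using $O(N+N^2/T^{2+4\eps})$ space.
Hence the Strong SetDisjointness Conjecture fails on its entire polynomial range.
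The constant $\eps$ given by our proof is extremely small, and we make no attempt to optimize it.

For two-dimensional substring indexing and for document listing with two patterns
we obtain the same space and query bounds, plus the time to read the patterns.

We define the problems and outline the solution in Sect.~\ref{sec:problem}.
Sections~\ref{sec:inner} and~\ref{sec:stream} develop two tools,
one based on \cite{AV26} and one based on function inversion \cite{Hellman80,FN99}.
Section~\ref{sec:empty} combines them to decide emptiness,
and Sect.~\ref{sec:fsi} turns this into a solution for reporting.
Section~\ref{sec:strings} treats the string problems,
and Sect.~\ref{sec:conclusions} lists what remains open.

\section{Fast Set Intersection Problem}\label{sec:problem}

\begin{definition}
A database consists of non-empty sets $S_1,S_2,\ldots$ with $\sum_i|S_i|=N$.
A query is a pair of indices $i,j$.
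The \emph{fast set intersection} (FSI) problem is to list $S_i\cap S_j$.
The \emph{intersection-empty query} problem is to decide whether $S_i\cap S_j=\emptyset$.
\end{definition}

We use the word RAM with $\Theta(\log N)$-bit words and standard arithmetic, and an element fits in a word.
All our queries are deterministic and always correct.
The preprocessing makes random choices, checks them, and repeats them if necessary.
It takes expected polynomial time.
Hash tables are static, with linear space and constant worst case lookup time \cite{FKS84}.
We write $[k]=\{1,\ldots,k\}$.

The standard solution for emptiness scans a set if it has at most $\sqrt N$ elements,
and keeps a table of answers for all pairs of larger sets.
If we lower the threshold to $\sqrt N/\lambda$, the table becomes too large by a factor of $\lambda^2$.
Our task is to compress this table.

We cut the table into small \emph{tiles}.
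A random sample of the elements \emph{catches} every pair of sets with a large intersection.
The other pairs of a tile have few common elements, so the list of these elements is short.
We do not store this list.
Instead we search it by function inversion, which regenerates only a small part of it.

To regenerate the list, a query has to know all the caught pairs of its tile.
For elements that belong to few sets, an inverted index finds these pairs.
For the other elements we need many inner products of sampled incidence vectors.
The sample is smaller than the database, so we can afford to store it with redundancy.
However, the speed-up that we need is a large power of the redundancy that we can afford.
The next section provides such a speed-up.

\section{Inner Product Query Solution}\label{sec:inner}
Fix a prime field $\F$ with $N<|\F|\le 2N$.
Following Alman and Vassilevska Williams \cite{AV26},
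we split a matrix product into a part that is cheap to compute and a part that is cheap to store.

\begin{definition}
A \emph{scheme} for multiplying $A\in\F^{M\times D}$ by $B\in\F^{D\times M'}$ consists of
linear encodings $A\mapsto\hat A$ and $B\mapsto\hat B$,
a bilinear map $\Phi$, and a subspace $V\subseteq\F^{M\times M'}$,
such that $AB-\Phi(A,B)\in V$ for all $A,B$.
\begin{itemize}
\item It has \emph{blow-up} $\beta$ if $\hat A$ and $\hat B$ have at most $\beta MD$ and $\beta DM'$ coordinates.
\item It has \emph{residue} $\delta$ if $\dim V\le\delta MM'$.
\item It has \emph{cost} $(r,\rho,\rho')$ if every entry of $\Phi(A,B)$ is a sum of at most $r$ products
$\ell(\hat A)\ell'(\hat B)$, where $\ell$ and $\ell'$ are linear forms
with at most $\rho$ and $\rho'$ non-zero coefficients.
\end{itemize}
\end{definition}

We first build a scheme that saves on reading $A$ only.
Its cancellations are a variant of the identity of Sch\"onhage \cite{Sch81}, which also underlies \cite{AV26}.
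We permute the roles of the three matrices and choose very unbalanced dimensions,
in the spirit of Lotti and Romani \cite{LR83}.
The point is that the blow-up does not depend on the parameter $q$.
The notation $O_q$ hides a constant that depends only on $q$.

\begin{lemma}\label{lem:oneside}
There is an absolute constant $c_0$ such that for all integers $q\ge2$ and $d\ge1$
there is a scheme with $D=q^{5d}$ and $M,M'\le2^{O_q(d)}$ that has
blow-up $c_0^d$, residue $2\cdot2^{-d}$ and cost $((c_0q^2)^d,\,1,\,(c_0q^5)^d)$.
\end{lemma}

\begin{proof}
Let $h=5d$, $L=2qh$, $a=2^{21}q$ and $Q=\{0,\ldots,q-1\}$.
Let $n_k=\binom Lk(q-1)^{L-k}$ be the number of strings in $Q^L$ with exactly $k$ zeros.
For $1\le k\le h$ we have $n_{k-1}/n_k=k(q-1)/(L-k+1)\le1/2$.
Also, $\binom Lh\ge(2q)^h$ and $(1-1/q)^q\ge1/4$ give $n_h/q^L\ge2^h16^{-h}$.
Therefore,
\begin{equation}\label{eq:count}
\sum_{k<h-d}n_k\le2^{-d}n_h
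\qquad\text{and}\qquad
q^L\le8^hn_h .
\end{equation}

\emph{Indices.}
Below, $T$ and $T'$ range over the $h$-element subsets of $[L]$, and $\bar T=[L]\setminus T$.
For a string $u$ of length $L$, let $u_T$ be its subsequence at the positions $T$.
The rows of $A$ are indexed by the triples $(T,u_{\bar T},v_{\bar T})$
with $u_{\bar T}\in[a]^{L-h}$ and $v_{\bar T}\in(Q\setminus\{0\})^{L-h}$.
The columns of $A$ and the rows of $B$ are indexed by $Q^h$, and the columns of $B$ by $[a]^h$.
Thus $M=n_ha^{L-h}$, $D=q^h$ and $M'=a^h$.
An entry of $AB$ is named by a triple $(T,u,v_{\bar T})$ with $u\in[a]^L$, where $u_T$ gives its column.

\emph{Encodings.}
We define functions $A_T(u,v)$ and $B_T(u,v)$ for $u\in\{0,\ldots,a\}^L$ and $v\in Q^L$.
If $u_{\bar T}$ contains a zero then $A_T(u,v)=0$.
Otherwise, with $Z=\{l\in\bar T:v_l=0\}$, let
\[
A_T(u,v)=(-1)^{|Z|}\sum_{v'}A[(T,u_{\bar T},v'_{\bar T}),\,v_T],
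\]
where $v'$ ranges over the strings obtained from $v$ by putting non-zero symbols at the positions $Z$.
The function $A_T$ does not depend on $u_T$.
For every $l\notin T$, its sum over $v_l\in Q$, with all other coordinates fixed, is zero.
Let $B_T(u,v)=B[v_T,u_T]$ if $u_T$ contains no zero, and $B_T(u,v)=0$ otherwise.

Put $F=\sum_TA_T$ and $G=\sum_TB_T$.
The encoding $\hat A$ is the table of all values of $F$, and $\hat B=B$.
By (\ref{eq:count}) the blow-up is at most
\[
\frac{(a+1)^Lq^L}{n_ha^{L-h}q^h}\le e^{L/a}\,8^h(a/q)^h\le2^{25h}=2^{125d}.
\]

\emph{Two identities.}
From now on $u\in[a]^L$. Let $H_0=\sum_TA_TB_T$. Then
\begin{equation}\label{eq:entry}
(AB)[T,u,v_{\bar T}]=\sum_{v_T\in Q^h}H_0(u,v).
\end{equation}
Indeed, the term $A_TB_T$ contributes exactly this entry.
For $T'\ne T$ take $l\in T\setminus T'$.
Since $B_{T'}$ does not depend on $v_l$ and $A_{T'}$ sums to zero over $v_l$,
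the term $A_{T'}B_{T'}$ contributes nothing.

For $R\subseteq[L]$, let $u^R$ be $u$ with zeros put at the positions $R$, and define
\[
H(u,v)=\sum_{|R|\le d}(-1)^{|R|}F(u^R,v)\,G(u^R,v).
\]
The product $A_T(u^R,v)B_{T'}(u^R,v)$ equals $A_T(u,v)B_{T'}(u,v)$ if $R\subseteq T\setminus T'$,
and is zero otherwise.
Hence $A_TB_{T'}$ appears in $H$ with coefficient $\sum_{R\subseteq T\setminus T',\,|R|\le d}(-1)^{|R|}$.
This coefficient is $1$ if $T=T'$, and $0$ if $1\le|T\setminus T'|\le d$.
In every other case, $A_TB_{T'}$ does not depend on the more than $d$ coordinates $u_l$ with $l\in T\setminus T'$.

It follows that $H=H_0+E$ with $E\in\mathcal E$,
where $\mathcal E$ is the span of the functions on $[a]^L\times Q^L$
that do not depend on some $d$ of the coordinates of $u$.
By (\ref{eq:count}), and since $MM'=n_ha^L$,
\begin{equation}\label{eq:dimE}
\dim\mathcal E\le\binom Ld a^{L-d}q^L
\le\Bigl(\frac{10eq\cdot8^5}{a}\Bigr)^dMM'\le2^{-d}MM'.
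\end{equation}

\emph{The scheme.}
Call $v_T$ \emph{sparse} if it has at most $d$ non-zero symbols, and define
\[
\Phi(A,B)[T,u,v_{\bar T}]=\sum_{v_T\text{ sparse}}H(u,v).
\]
By (\ref{eq:entry}), the corresponding entry of $AB-\Phi(A,B)$ is
\[
\sum_{v_T\text{ not sparse}}H_0(u,v)\;-\sum_{v_T\text{ sparse}}E(u,v).
\]
The matrix of first sums is a fixed linear image of the values $H_0(u,v)$
for which $v$ has fewer than $h-d$ zeros.
By (\ref{eq:count}) there are at most $2^{-d}MM'$ such values.
The matrix of second sums is a fixed linear image of $E\in\mathcal E$.
We take $V$ to be the sum of the ranges of these two linear maps.
By (\ref{eq:dimE}) the residue is $2\cdot2^{-d}$.

There are at most $(eL/d)^d=(10eq)^d$ sets $R$, and at most $2^hq^d=(32q)^d$ sparse strings.
A value of $F$ is a single coordinate of $\hat A$.
A value of $G$ is a sum of at most $\binom Lh\le(2eq)^{5d}$ entries of $B$.
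So all the claims hold with $c_0=2^{125}$.
\qed
\end{proof}

Next we combine this scheme with its transpose, which gives a saving on both sides.
Let $c=c_0^3$, and write $c=2^\gamma$ for an integer $\gamma$.

\begin{lemma}\label{lem:twoside}
For all $q\ge2$ and $d\ge1$ there is a scheme with $D=q^{10d}$ and $M=M'\le2^{O_q(d)}$
that has blow-up $c^d$ and residue $4\cdot2^{-d}$,
in which an entry of $\Phi$ is computed from the encodings by $O(D(c/q)^d)$ operations.
\end{lemma}

\begin{proof}
Let $(\Phi_1,V_1)$ be the scheme of Lemma~\ref{lem:oneside}, with cost $(r,1,\rho)$.
By $AB=(B^{\mathsf T}A^{\mathsf T})^{\mathsf T}$ it yields a scheme $(\Phi_2,V_2)$
with the outer dimensions exchanged and with cost $(r,\rho,1)$.
Let $\mu_1,\mu_2$ be the two matrix products, viewed as bilinear maps.
Then $\mu_1\otimes\mu_2$ is the matrix product whose dimensions are the products of theirs.

Take the tensor products of the encodings, and let $\Phi=\Phi_1\otimes\Phi_2$.
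The blow-up is at most $c_0^{2d}$ and the cost is $(r^2,\rho,\rho)$.
Moreover,
\[
\mu_1\otimes\mu_2-\Phi=(\mu_1-\Phi_1)\otimes\mu_2+\Phi_1\otimes(\mu_2-\Phi_2).
\]
If $U_i$ is the whole output space of $\mu_i$,
this map takes values in $V_1\otimes U_2+U_1\otimes V_2$, so the residues add.
Finally, $r^2\rho=c_0^{3d}q^{9d}=D(c/q)^d$.
\qed
\end{proof}

\begin{theorem}\label{thm:inner}
For every integer $q\ge2$ there is a constant $C_q$ with the following property.
If $d\ge1$ and $m,k\ge2^{C_qd}$, then $m$ vectors in $\F^k$ can be stored in
$O(c^dmk+2^{-d}m^2)$ space so that the inner product of any two is computed in $O(k(c/q)^d)$ time.
\end{theorem}

\begin{proof}
Let $A$ have the vectors as its rows and let $B=A^{\mathsf T}$.
Use the scheme of Lemma~\ref{lem:twoside}.
After padding with zeros, cut $A$ into $M\times D$ blocks $A_{It}$ and $B$ into $D\times M$ blocks $B_{tJ}$.
We store the encoding of every block.
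For every $I,J$ we also store the coordinates, in a fixed basis of $V$, of
\[
\sum_t\bigl(A_{It}B_{tJ}-\Phi(A_{It},B_{tJ})\bigr)\in V .
\]
The basis and the linear forms of the scheme are stored once, in $2^{O_q(d)}$ words.
Choose $C_q$ so that $2^{C_qd}$ exceeds this number, as well as $D$ and $q^dM^2$.
The space bound follows.

A query recovers one entry of a stored matrix in $O(M^2)=O(kq^{-d})$ time.
It adds the same entry of $\Phi(A_{It},B_{tJ})$ for each of the $O(k/D)$ values of $t$.
\qed
\end{proof}

\section{Stream Searching Solution}\label{sec:stream}
Here we search a list that is not stored, but whose parts can be regenerated.
We use function inversion, due to Hellman \cite{Hellman80} and Fiat and Naor \cite{FN99}.
It was applied to searching implicit sets in \cite{GGHPV20,KP19,ACDI23}.
Lemma~\ref{lem:invert} is a version of the Fiat--Naor theorem.
We prove it in order to have the exact form that we need.

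\begin{lemma}\label{lem:invert}
Let $p\le\Lambda\le N$ and $\tau$ be positive integers with $4\tau^3\le\Lambda$,
and consider at most $N^2$ functions $f:[\Lambda]\to[p]\cup\{\bot\}$.
Using $O(\Lambda\tau^2\log N)$ shared words and $O((\Lambda/\tau)\log N)$ words per function,
we can decide whether a given $y\in[p]$ is a value of a given $f$
by $O(\tau^3\log N)$ evaluations of $f$ and other operations.
\end{lemma}

\begin{proof}
For each $f$ we keep a hash table of the at most $\Lambda/\tau$ values that have more than $\tau$ preimages.
Let $f'(z)=p+z$ if $f(z)$ is such a value or is $\bot$, and let $f'(z)=f(z)$ otherwise.
Every value of $f'$ has at most $\tau$ preimages.

Choose a uniformly random map $g:[2\Lambda]\to[\Lambda]$.
A \emph{chain} is a sequence $z_1,\ldots,z_\tau$ with $z_{l+1}=g(f'(z_l))$,
and its \emph{values} are $f'(z_1),\ldots,f'(z_\tau)$.
Take $b=\lfloor\Lambda/(4\tau^3)\rfloor$ chains with independent uniform starting points.
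A chain is \emph{clean} if its values are distinct and occur in no other chain.
We store the starting point of each clean chain in a hash table, keyed by its last value.

Fix a point $z$, one of the chains, and a position in that chain.
At least $(\Lambda-\tau^2)^{\tau-1}$ sequences have $z$ at that position and have distinct values.
The chain equals each of them with probability $\Lambda^{-\tau}$,
so it equals one of them with probability at least $3/(4\Lambda)$.
Condition on such a sequence, and generate the other chains while revealing $g$ as needed.
They can first meet a value of the fixed chain only when a fresh uniform point
falls among the at most $\tau^2$ preimages of its values.
This has probability at most $b\tau^3/\Lambda\le1/4$.

So with probability at least $1/(2\Lambda)$ the fixed chain is clean and has $z$ at the fixed position.
These $b\tau$ events are disjoint.
Hence $z$ lies on a clean chain with probability at least $b\tau/(2\Lambda)\ge1/(16\tau^2)$.
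We repeat the construction independently $\lceil64\tau^2\ln N\rceil$ times,
sharing the maps $g$ among all the functions.
By a union bound over at most $N^3$ pairs $(f,z)$,
with probability at least $1-1/N$ every point of every function lies on some clean chain.

Given $y$, we first look in the table of values with many preimages.
Then, for each $g$, we apply $f'\circ g$ repeatedly, starting from $y$,
until we meet a stored last value or have made $\tau$ steps.
If we meet one, we regenerate its chain and accept if $y$ is among its values.
An accepted $y$ is a value of $f$.
Conversely, if $y$ is a value of a clean chain,
then the first stored value that we meet is the last value of that chain, and we accept.
\qed
\end{proof}

\begin{definition}
A \emph{$(W,w)$-stream} is the concatenation of the outputs of a numbered sequence of deterministic steps.
Each step can be run on its own, given its number, and outputs a list of items from $[p]$.
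Each step takes at most $w\ge1$ time, and all of them together take at most $W$ time.
\end{definition}

\begin{lemma}\label{lem:stream}
With the parameters and the space of Lemma~\ref{lem:invert},
we can preprocess at most $N^2$ $(W,w)$-streams, each with at most $\Lambda$ items,
so that membership of an item in a stream is decided in time
$O(\tau^3\log N\cdot(W\tau/\Lambda+w+\log N))$.
\end{lemma}

\begin{proof}
Let $f(z)$ be the $z$-th item of the stream, or $\bot$ if there is none.
Group consecutive steps into segments, closing a segment as soon as its time reaches $W\tau/\Lambda$.
There are at most $\Lambda/\tau+1$ segments, and each takes at most $W\tau/\Lambda+w$ time.
For each segment we store its first step and the number of items that precede it.
To evaluate $f(z)$, we find the right segment by binary search and run it.
Now apply Lemma~\ref{lem:invert}.
\qed
\end{proof}

\section{Intersection-Empty Query Solution}\label{sec:empty}
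Let $n=\lceil\sqrt N\rceil$ and $\lambda=2^s$, where $s=\lfloor\eps_0\log_2N\rfloor$.
Finitely many powers of $\lambda$ appear below.
Their exponents, including those written as $O(1)$, are absolute constants that do not depend on $\eps_0$.
We fix $\eps_0>0$ so small that all these powers are at most $N^{1/8}$.
We may assume that $N$ exceeds a suitable constant, so in particular $\log N\le\lambda$.

\subsection{Searching in a Tile}
Consider $m=n\lambda$ sets $S'_1,\ldots,S'_m$.
Suppose that the ordered pairs of indices are partitioned into $O(m^2/p)$ \emph{tiles} of at most $p$ pairs each.
Sample every element independently with probability $1/K$.

\begin{definition}
A pair $(i,j)$ is \emph{caught} if $S'_i\cap S'_j$ contains a sampled element.
The \emph{mask} of a tile is the table that tells which of its pairs are caught.
A \emph{witness stream} of a tile is a stream whose items are exactly
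the uncaught pairs $(i,j)$ of the tile with $S'_i\cap S'_j\ne\emptyset$,
each occurring at most $|S'_i\cap S'_j|$ times.
Its steps may read the mask.
\end{definition}

With probability at least $1-m^2e^{-\lambda}=1-o(1)$,
every uncaught pair has at most $K\lambda$ common elements.
We only use samples with this property.

\begin{lemma}\label{lem:tile}
Let $K,p=\lambda^{O(1)}$ be integers with $p\ge K^3\lambda^{16}$,
and suppose that every tile has a witness $(W,w)$-stream.
Using $O(N)$ additional space, and given the mask of the tile of $(i,j)$,
we can decide whether $S'_i\cap S'_j=\emptyset$ in $O(K^3\lambda^{16}(W/p+w))$ time.
\end{lemma}

\begin{proof}
The sets intersect if and only if $(i,j)$ is caught or occurs in the witness stream of its tile.
This stream has at most $\Lambda=pK\lambda$ items.
Apply Lemma~\ref{lem:stream} with $\tau=K\lambda^4$, which satisfies $4\tau^3\le\Lambda$.
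A tile needs $O(p\lambda^{-3}\log N)=O(p/\lambda^2)$ words,
so all the tiles need $O(m^2/\lambda^2)=O(N)$ words.
The shared space is $\lambda^{O(1)}$.
The time is $O(K^3\lambda^{13}(W\lambda^3/p+w+\lambda))$.
\qed
\end{proof}

Masks are never stored. A query computes the mask of its own tile once, before it searches the stream.

\subsection{Preprocessing}
We rename the elements to lie in $[N]$, and store every set both as an array and as a hash table.
A set is \emph{small} if it has at most $n/\lambda$ elements,
\emph{large} if it has more than $n\lambda$ elements, and \emph{medium} otherwise.
At most $n\lambda$ sets are not small, and at most $n/\lambda$ sets are large.
We store the answer for every pair of a large set and a set that is not small.

We number the medium sets $S_1,\ldots,S_m$, adding empty sets so that $m=n\lambda$.
An element is \emph{rare} if it belongs to at most $n/\lambda^{25}$ medium sets, and \emph{frequent} otherwise.
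There are at most $n\lambda^{25}$ frequent elements.
Let $R_i$ and $F_i$ be the rare and the frequent elements of $S_i$.
We treat the two families separately.

\subsubsection{Rare Elements.}
Let $K_1=\lambda^2$ and $y=\lambda^{24}$.
Split $[m]$ into $\lceil m/y\rceil$ groups of at most $y$ indices.
The tiles are the sets $\{i\}\times Y$, where $Y$ is a group, so $p=y\ge K_1^3\lambda^{16}$.
For each group $Y$ we store a hash table that maps an element $e$ to the list
$Y(e)=\{j\in Y:e\in R_j\}$, whenever this list is non-empty.

A tile is \emph{overloaded} if $\sum_{e\in R_i}|Y(e)|>n\lambda$.
For such a tile we store the answers for all its pairs.
For every other tile we define a witness stream with one step for each $e\in R_i$.
This step outputs the uncaught pairs $(i,j)$ with $j\in Y(e)$.
Thus $W=O(n\lambda)$ and $w=O(y)$.
We draw a sample $Z_1$ with rate $1/K_1$, store the arrays $R_i$ and $R_i\cap Z_1$,
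and apply Lemma~\ref{lem:tile} to the tiles that are not overloaded.

We also require that each of these tiles satisfies
\begin{equation}\label{eq:sample}
\sum_{e\in R_i\cap Z_1}(1+|Y(e)|)\le4n/\lambda .
\end{equation}
The left side is a sum of independent variables in $[0,y+1]$, with expectation at most $2n/\lambda$.
By the Chernoff bound, (\ref{eq:sample}) fails with probability at most $\exp(-2n/(3\lambda(y+1)))$.
Hence it holds for all these tiles with probability $1-o(1)$.

\subsubsection{Frequent Elements.}
Recall that $c=2^\gamma$. We choose, in this order,
\[
d=2s,\qquad K_2=\lambda^{2\gamma+26},\qquad
x=(K_2^3\lambda^{42})^6=\lambda^{\xi},\qquad q=2^{\gamma+\xi},
\]
where $\xi=36\gamma+720$.
Then $q$ is an absolute constant, and
\begin{equation}\label{eq:params}
c^d=\lambda^{2\gamma},\qquad 2^{-d}=\lambda^{-2},\qquad (c/q)^d=x^{-2}.
\end{equation}
This choice is not circular precisely because $c$ does not depend on $q$.

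We draw a sample $Z_2$ of the frequent elements with rate $1/K_2$.
We require that $|Z_2|\le k$, where $k=\lceil2n/\lambda^{2\gamma+1}\rceil$.
By the Chernoff bound this holds with probability $1-o(1)$.
We store the incidence vectors of the sets $F_i\cap Z_2$, padded to length $k$, by Theorem~\ref{thm:inner}.
The theorem applies because $2^{C_qd}=\lambda^{O(1)}$.
As $|\F|>N$, a pair is caught if and only if its inner product is non-zero.

Split $[m]$ into $\lceil m/x\rceil$ groups of at most $x$ indices.
The tiles are the products $X\times Y$ of two groups, so $p=x^2\ge K_2^3\lambda^{16}$.
We keep the frequent elements in an array, cut into $O(n\lambda^{25}/x)$ batches of at most $x$ elements.
The witness stream of $X\times Y$ has one step for each batch.
The step uses the hash tables to build the incidence matrices of $X$ and of $Y$ with the batch.
It multiplies the first by the transpose of the second,
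and outputs the uncaught pairs that have a non-zero entry.

Strassen's algorithm \cite{Strassen69} multiplies $x\times x$ matrices
in $O(x^{\log_27})=O(x^{17/6})$ operations.
Thus $w=O(x^{17/6})$ and $W=O(n\lambda^{25}x^{11/6})$.
We apply Lemma~\ref{lem:tile} to these tiles as well.

\begin{theorem}\label{thm:emptyspace}
This data structure consists of $O(N)$ numbers of $O(\log N)$ bits each.
\end{theorem}

\begin{proof}
The sets, their parts and the lists $Y(e)$ have total size $O(N)$.
The table for the large sets has at most $n^2$ entries.
Each application of Lemma~\ref{lem:tile} takes $O(N)$ space.

For a fixed $i$ we have $\sum_Y\sum_{e\in R_i}|Y(e)|\le n\lambda\cdot n/\lambda^{25}$,
so at most $n/\lambda^{25}$ of its tiles are overloaded.
All the overloaded tiles therefore hold at most $m\cdot y\cdot n/\lambda^{25}=n^2$ pairs.

By (\ref{eq:params}), the inner product structure takes $O(\lambda^{2\gamma}mk+m^2/\lambda^2)=O(n^2)$ space.
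Every stored number is bounded by a polynomial in $N$.
\qed
\end{proof}

\subsection{Query Answering}
If one of the two sets is small, we look up each of its elements in the other set.
Otherwise, if one of them is large, we read the stored answer.
In the remaining case both sets are medium, and we test $R_i\cap R_j$ and $F_i\cap F_j$ separately.
For an overloaded tile the answer is stored.
For any other tile we compute the mask and use Lemma~\ref{lem:tile}.

\begin{theorem}\label{thm:emptytime}
An intersection-empty query takes $O(N^{1/2-\eps_0})$ time.
\end{theorem}

\begin{proof}
We show that every case takes $O(n/\lambda)$ time.
This is clear for a small set and for a stored answer.

For the rare elements, we compute the mask of $\{i\}\times Y$
by going over the lists $Y(e)$ for all $e\in R_i\cap Z_1$.
By (\ref{eq:sample}) this takes $O(y+n/\lambda)$ time.
The search then takes
\[
O\bigl(\lambda^{6}\lambda^{16}(n\lambda/\lambda^{24}+y)\bigr)=O(n/\lambda+\lambda^{O(1)}).
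\]

For the frequent elements, we compute the mask by at most $x^2$ inner product queries.
By (\ref{eq:params}) each takes $O(k/x^2)$ time, for a total of $O(k)=O(n/\lambda)$.
Since $x^{1/6}=K_2^3\lambda^{42}$, the search takes
\[
O\bigl(K_2^3\lambda^{16}(n\lambda^{25}x^{-1/6}+x^{17/6})\bigr)=O(n/\lambda+\lambda^{O(1)}).
\]
By the choice of $\eps_0$, the terms $\lambda^{O(1)}$ are $O(n/\lambda)$.
\qed
\end{proof}

\begin{corollary}\label{cor:empty}
The intersection-empty query problem has a solution with $O(N)$ space and
$O(N^{1/2-\eps_0})$ worst case query time.
\end{corollary}

\section{Fast Set Intersection Solution}\label{sec:fsi}
From now on $\eps=\eps_0/4$.
We solve a more general problem \cite{FKMS01}, which also covers the string applications.

\begin{definition}
The \emph{common colors query} (CCQ) problem is to preprocess an array of $N$ colors.
A query gives two intervals of the array, which may overlap,
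and asks for every color that appears in both, each listed once.
\end{definition}

FSI is the special case in which the array lists the sets one after the other.
We begin with the decision version.

\begin{lemma}\label{lem:test}
An array of $N\ge2$ colors from $[N]$ can be stored in $O(N\log N)$ bits so that we can
test in $O(N^{1/2-2\eps})$ time whether two intervals have a common color.
\end{lemma}

\begin{proof}
Let $b=\lceil N^\eps\rceil$.
For each $t=0,\ldots,\lceil1/\eps\rceil$, cut the array into aligned blocks of length $b^t$,
and form the set of colors of each block.
These sets have total size $O(N)$, and we preprocess them as in Sect.~\ref{sec:empty}.
An interval is a union of at most $2b$ blocks of each length.
Hence a test reduces to $O(b^2)$ intersection-empty queries, each taking $O(N^{1/2-4\eps})$ time.
\qed
\end{proof}

\subsection{Preprocessing}
Like Cohen and Porat \cite{CP10}, we split the elements recursively
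and use emptiness tests to prune the search.
Our tests need more bits than their bit matrices, so we use a tree of large degree.

Let $n_0=N\ge2$ and $n_{t+1}=n_t^{1-\eps}$.
The last level is the first $t$ with $n_t^\eps<2$.
Thus $n_{t+1}\le n_t/2$ before the last level, and $1<n_t=O(1)$ at the last level.

Every node handles a set of colors, and the root, at level $0$, handles all of them.
The \emph{array} of a node is the subsequence of the input formed by its colors,
and its \emph{weight} is the length of this array.
A node is a leaf if it handles a single color or lies at the last level.

An internal node at level $t$ hands its colors to its children one by one.
It opens a new child whenever the next color would bring the weight of the current, non-empty, child above $n_{t+1}$.
Consequently, a node at level $t$ that handles more than one color has weight at most $n_t$.

\begin{lemma}\label{lem:nodes}
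A node at level $t$ has $O(n_t^\eps)$ children, and level $t$ has at most $4N/n_t$ nodes.
\end{lemma}

\begin{proof}
Any two consecutive children together weigh more than $n_{t+1}$.
So an internal node of weight $w\le n_t$ has at most $2w/n_{t+1}+1$ children.
By induction, level $t+1$ has at most $2N/n_{t+1}+4N/n_t\le4N/n_{t+1}$ nodes.
\qed
\end{proof}

An internal node of weight $w$ renames its colors to lie in $[w]$
and stores the structure of Lemma~\ref{lem:test} for its array.
For each child, it also stores the sorted list of the positions that the child occupies in this array.
All these numbers have $O(\log w)$ bits, and we pack them into words.
A leaf stores its array with the original names of the colors.

\begin{theorem}\label{thm:space}
The tree takes $O(N)$ words.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:nodes} there are $O(N)$ nodes,
so we can spend a constant number of words on each.
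The arrays of the leaves have total length $N$.
The nodes of one level have total weight at most $N$,
so the internal nodes of level $t$ take $O(N\log n_t)$ bits.
Finally, $\sum_t\log n_t\le(\log N)/\eps$, so all the levels take $O(N\log N)$ bits.
\qed
\end{proof}

\subsection{Query Answering}
We start at the root with the two query intervals.
At an internal node we test whether they have a common color, and stop if they do not.
If they do, we translate both intervals to each child by binary search, and continue in every child.
At a leaf with a single color, we report the color if both intervals are non-empty.
Any other leaf has constant weight, and we inspect it directly.
Every color belongs to exactly one leaf, so every common color is reported once.

\begin{theorem}\label{thm:time}
A query takes $O(N^{1/2-\eps}(\out+1)^{1/2+\eps})$ time.
\end{theorem}

\begin{proof}
Let $\alpha=1/2-\eps$.
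The work at the root is $O(N^\alpha)$, which settles the case $\out=0$.
Assume now that $\out\ge1$.

Call an internal node \emph{positive} if its test finds a common color.
We charge each positive node for the binary searches, tests and leaf inspections of its children.
By Lemmas~\ref{lem:test} and~\ref{lem:nodes}, the charge at level $t$ is
$O(n_t^\eps\cdot n_t^{1/2-2\eps})=O(n_t^\alpha)$.
The nodes of one level handle disjoint sets of colors,
so at most $\min(\out,4N/n_t)$ of them are positive.
Up to a constant factor, the total charge is at most
\[
\sum_{t:\;n_t\le N/\out}\out\cdot n_t^\alpha\;+\sum_{t:\;n_t>N/\out}N\,n_t^{\alpha-1}.
\]
Since $n_{t+1}\le n_t/2$, both sums are dominated by geometric series.
Each is $O(\out\cdot(N/\out)^\alpha)$, which is the claimed bound.
\qed
\end{proof}

\begin{corollary}\label{cor:main}
There is an absolute constant $\eps>0$ such that the FSI problem and the CCQ problem have solutions
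with $O(N)$ space and worst case query time $O(N^{1/2-\eps}(\out+1)^{1/2+\eps})$.
\end{corollary}

\subsection{Using More Space}
The linear space solution yields a whole tradeoff.

\begin{theorem}
For every $1\le B\le N$, the FSI problem has a solution with $O(N^2/B)$ space and
$O(B^{1/2-\eps}(\out+1)^{1/2+\eps}+\out)$ query time.
For every $T\ge1$, the intersection-empty query problem has a solution with
$O(N+N^2/T^{2+4\eps})$ space and $O(T)$ query time.
\end{theorem}

\begin{proof}
At most $N/B$ sets have more than $B$ elements.
For each of them we store its intersections with all the sets, which takes $O(N)$ space.
We pack the other sets greedily into $O(N/B)$ groups, each of total size at most $B$.
For every two groups we build the structure of Corollary~\ref{cor:main} on their sets, in $O(B)$ space.
This proves the first claim.

With Corollary~\ref{cor:empty} in place of Corollary~\ref{cor:main},
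the same construction decides emptiness in $O(B^{1/2-\eps})$ time.
Take $B=\min(N,T^{2+4\eps})$, and note that $(2+4\eps)(1/2-\eps)\le1$.
\qed
\end{proof}

For $T=N^\tau$ with any fixed $0<\tau<1/2$, this space is polynomially smaller than $N^2/T^2$.
So the Strong SetDisjointness Conjecture fails at each such $\tau$.

\section{Two-Dimensional Substring Indexing Solution}\label{sec:strings}
We use the known reductions to the CCQ problem \cite{FKMS01,Muthu02}.
A generalized suffix tree of strings of total length $N$ takes $O(N)$ space.
With hash tables at its nodes, it finds in $O(|P|)$ time
the interval of leaves whose suffixes begin with a pattern $P$.

\begin{definition}
In the \emph{two-dimensional substring indexing} problem we preprocess pairs of strings of total length $N$.
A query $(P_1,P_2)$ asks for the pairs whose first string contains $P_1$ and whose second string contains $P_2$.
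\end{definition}

\begin{theorem}\label{thm:2d}
This problem has a solution with $O(N)$ space and query time
$O(|P_1|+|P_2|+N^{1/2-\eps}(\out+1)^{1/2+\eps})$.
\end{theorem}

\begin{proof}
Build one suffix tree for the first strings and another for the second strings.
Color every leaf by the number of its pair, and concatenate the two arrays of leaves.
The patterns determine two intervals of this array, and their common colors are the answer.
Apply Corollary~\ref{cor:main}.
\qed
\end{proof}

\subsection{Document Listing Solution for Two Patterns}
Here we preprocess documents of total length $N$,
and a query asks for the documents that contain both $P_1$ and $P_2$.
We build one suffix tree for all the documents and color every leaf by its document.
The answer is again the set of common colors of two intervals, so Corollary~\ref{cor:main} applies.

\begin{corollary}
Document listing for two patterns has a solution with $O(N)$ space and the query time of Theorem~\ref{thm:2d}.
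\end{corollary}

\section{Conclusions}\label{sec:conclusions}
We showed that on the word RAM the square root bound is not optimal for set intersection in linear space.
The same holds for common colors queries, two-dimensional substring indexing
and document listing for two patterns.

We have not determined the optimal exponent.
Our $\eps$ is far too small to be of practical use,
mainly because the blocks in Lemma~\ref{lem:oneside} grow exponentially with $q$.
Our method also does not speed up computing the \emph{size} of an intersection,
since it does not count the common elements of a caught pair.
We leave open whether the size can be computed in linear space and $O(N^{1/2-\eps})$ time.

\end{document}
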